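\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\inv}{inv}
\newcommand{\PicS}{\mathbf{Pic}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
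\newcommand{\sep}{\mathrm{sep}}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\title{Polarizations and torsors over global fields and function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Poonen and Stoll asked whether every polarization on an abelian variety $A$ over a field $k$ comes from a line bundle on an $A$-torsor. Laga found counterexamples over function fields of Siegel modular varieties, and left the case of number fields open.

We settle the question for every finitely generated field $k$ of characteristic not $2$: the answer is yes for all abelian varieties over $k$ if and only if $k$ is finite or global. Over each of the other fields we construct a counterexample of dimension four. We also treat function fields of curves over an arbitrary non-real field $K$. There the cohomological form of the question has a positive answer exactly when the Sylow $2$-subgroups of $\Gal_K$ are procyclic. In particular, there are counterexamples over $\Q_p(t)$ and $\mathbb{C}(x,y)$.
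\end{abstract}

\section{Introduction}

\subsection{Context}

All fields in this paper have characteristic different from $2$.

Let $A$ be an abelian variety over a field $k$ and let $X$ be an $A$-torsor. Since $\PicS^0_X=A^\vee$, a line bundle $L$ on $X$ gives a homomorphism $\phi_L\colon A\to A^\vee$, $a\mapsto t_a^*L\otimes L^{-1}$. The same is true of a class $\ell$ in $\PicS_X(k)=\Pic(X_{k^{\sep}})^{\Gal_k}$. We say that $L$ or $\ell$ \emph{represents} this homomorphism. A polarization need not be represented by a line bundle on $A$ itself, but the polarizations of Jacobians and Prym varieties are represented on natural torsors. In their study of the Cassels--Tate pairing over global fields, Poonen and Stoll \cite[\S4]{PS} asked whether this is a general fact.

\begin{question}\label{q1}
Is every polarization on $A$ represented by a line bundle on some $A$-torsor?
\end{question}

Laga \cite{Laga} also considers the following cohomological form of the question.

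\begin{question}\label{q2}
Is every polarization on $A$ represented by an element of $\PicS_X(k)$ for some $A$-torsor $X$?
\end{question}

For a polarization $\lambda$ of degree invertible in $k$, he shows that Question \ref{q2} is equivalent to the existence of a theta group for the kernel $A[\lambda]$. He proves that both answers are yes if the degree is odd or $\dim A\le 2$. He also proves that both answers are no for certain generic abelian varieties of dimension $g\geq 7$, using work of Merkurjev--Scavia \cite{MS} and Totaro \cite{Totaro}. These counterexamples live over fields of transcendence degree $g(g+1)/2\ge 28$ over $\mathbb{C}$.

Much less was known for a given ground field. The answers are yes over local fields \cite[Lemma 1]{PS} and, for invertible degree, over fields of cohomological dimension at most $1$ \cite[Proposition 3.27]{Laga}. The case of $\Q$ and of number fields is raised as an open problem in \cite[\S1.2]{Laga}. Our aim is to determine how the answer depends on $k$.

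\subsection{Results}

In the setting of Poonen and Stoll's paper, the answer to their question is yes.

\begin{theorem}\label{thm:global}
Let $k$ be a global field and let $\lambda$ be a polarization, of any degree, on an abelian variety $A/k$. Then $\lambda$ is represented by a line bundle on an $A$-torsor that has points over every completion of $k$.
\end{theorem}

Over every larger finitely generated field the answer is no.

\begin{theorem}\label{thm:fg}
Let $k$ be a finitely generated field that is neither finite nor global, and let $g\geq 4$. Then there is a $g$-dimensional abelian variety over $k$ with a polarization of type $(1,\dots,1,8,8)$ for which the answer to Questions \ref{q1} and \ref{q2} is no.
\end{theorem}

Finite fields are covered by Lang's theorem, so we obtain:

\begin{corollary}
Let $k$ be a finitely generated field. The answer to Question \ref{q1} is yes for all abelian varieties over $k$ if and only if $k$ is finite or global. The same holds for Question \ref{q2}.
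\end{corollary}

The counterexamples are explicit.

\begin{example}
Let $J/\Q(t)$ be the Jacobian of the curve
\[
ty^2=(x^2-13)(x^2-17)(x^2-221),
\]
and let $A$ be the Weil restriction of $J_{\Q(\sqrt5,t)}$ to $\Q(t)$. Geometrically $A=J\times J$, and the matrix $\left(\begin{smallmatrix}3&1\\1&3\end{smallmatrix}\right)$ defines a polarization on $A$. It is not represented on any $A$-torsor. By Theorem \ref{thm:global}, its specialization at every nonzero algebraic value of $t$ is represented on a torsor.
\end{example}

An \emph{inversion} on a torsor $X$ is an involution $\iota$ with $\iota(a+x)=-a+\iota(x)$. Call $\lambda$ \emph{symmetrically representable} if it is represented by a $\iota$-invariant element of $\PicS_X(k)$ for some $(X,\iota)$. It is asked in \cite[\S4.4]{Laga} whether there is a polarization that can be represented on a torsor, but not by a symmetric line bundle. Together with Theorem \ref{thm:global}, the next result gives one over every global field.

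\begin{theorem}\label{thm:sym}
Over every global field $k$ there is a polarized abelian fourfold $(A,\lambda)$ that is not symmetrically representable, although $\lambda$ is represented by a symmetric line bundle on $A$ over every completion of $k$.
\end{theorem}

We next allow an arbitrary non-real field of constants. The trivial group counts as procyclic.

\begin{theorem}\label{thm:curves}
Let $K$ be a field in which $-1$ is a sum of squares, and let $k/K$ be a finitely generated extension of transcendence degree $1$. The following are equivalent:
\begin{enumerate}
\item The answer to Question \ref{q2} is yes for all polarizations over $k$ of invertible degree.
\item Every symplectic module over $k$ admits a theta group.
\item The Sylow $2$-subgroups of $\Gal_K$ are procyclic.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:functionfields}
Questions \ref{q1} and \ref{q2} have a negative answer over every finitely generated extension of transcendence degree at least $2$ of any field, and over every finitely generated transcendental extension of a nonarchimedean local field.
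\end{corollary}

So the answer is not governed by cohomological dimension. The fields $\Q(i)$, $\mathbb{C}(\!(x)\!)(y)$ and $\mathbb{C}(x,y)$ all have cohomological dimension $2$, and Question \ref{q2} has a positive answer over the first two only.

The equivalence of the first two conditions of Theorem \ref{thm:curves} holds over any field, because of the following realization theorem.

\begin{theorem}\label{thm:realize}
Every symplectic module over a field $k$ is an orthogonal direct summand of $A[\lambda]$ for some abelian variety $A/k$ and some polarization $\lambda$ of invertible degree.
\end{theorem}

With Theorem \ref{thm:global}, this shows that every symplectic module over a global field admits a theta group. The embedding problems of \cite[\S5.1]{Laga} are therefore always solvable over global fields, although their classes are in general not negligible. This can be compared with Scavia's theorem that mod $2$ Galois representations of global fields lift modulo $4$ \cite{Scavia}.

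We leave two points open. We do not decide Question \ref{q1}, as opposed to Question \ref{q2}, for general $K$ in the procyclic case of Theorem \ref{thm:curves}. We also do not decide whether Theorem \ref{thm:fg} has an analogue in dimension $3$ over every such field.

\subsection{Methods}

Let $c_\lambda\in\HH^1(k,A^\vee)$ be the obstruction to representing $\lambda$ on $A$. Question \ref{q2} asks whether $c_\lambda$ is divisible by $\lambda$. Over a global field, Poonen and Stoll proved that $\langle x,\lambda x\rangle=\langle x,c_\lambda\rangle$ for the Cassels--Tate pairing. We observe that this identity and duality force $c_\lambda\in\lambda\Sha(A)$. Theorem \ref{thm:global} is thus a short consequence of their work, which seems to have been overlooked.

The symmetric problem is obstructed by a reciprocity law. For the Weil restriction of the Jacobian of $y^2=(x^2-a)(x^2-b)(x^2-ab)$, a symmetric representative yields a solution of a linear equation between cup products with coefficients in $\F_4$. This equation can be locally soluble and globally insoluble. The mechanism, and the numbers $13$, $17$ and $5$, are those of the Serre--Tate counterexample to the Hasse norm principle \cite[Exercise 5]{CF}. Poonen and Rains \cite{PR} had already given a theta characteristic torsor over $\Q$ that is nontrivial but locally trivial. To pass from Theorem \ref{thm:sym} to Theorem \ref{thm:fg}, we take the quadratic twist by a uniformizer. Inertia then acts on any theta group by an inversion, so a solution for the twist specializes to a symmetric solution over the residue field.

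The positive half of Theorem \ref{thm:curves} combines Poincar\'e duality on a curve with a compactly supported version of the quadratic map attached to a theta group by Zarhin \cite{Zarhin} and Poonen--Rains \cite{PR}. Related quadratic forms occur in work of Sawin and Wood on $3$-manifolds \cite{SW}. For the negative half we build a module over $K(y)$ whose obstruction class is a cup product. One factor is a Kummer class of $K$. The other is a geometric version of the locally trivial class in Wang's counterexample to Grunwald's theorem \cite{Wang}.

\subsection{Organization}

Section \ref{sec:prelim} recalls what we need about torsors and theta groups. Section \ref{sec:global} proves Theorems \ref{thm:global} and \ref{thm:realize}. Section \ref{sec:fourfolds} constructs the fourfolds of Theorems \ref{thm:fg} and \ref{thm:sym}. Section \ref{sec:curves}, which does not depend on Section \ref{sec:fourfolds}, proves Theorem \ref{thm:curves} and Corollary \ref{cor:functionfields}.

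\section{Preliminaries}\label{sec:prelim}

We identify finite \'etale group schemes over $k$ with finite groups carrying a continuous $\Gal_k$-action. For $a\in k^\times$, we write $(a)\in\HH^1(k,\F_2)$ for its Kummer class.

\subsection{Torsors and polarizations}

Let $\lambda$ be a polarization on $A/k$. The line bundles on $A$ representing $\lambda$ form an $A^\vee$-torsor $\PicS_A^\lambda$, with class $c_\lambda\in\HH^1(k,A^\vee)$. The symmetric ones form an $A^\vee[2]$-torsor, with class $s_\lambda\in\HH^1(k,A^\vee[2])$. The latter torsor is isomorphic to the torsor of quadratic refinements of the alternating form $e_2(x,\lambda y)$ on $A[2]$; see \cite[\S3]{PR}.

The next lemma is part of \cite[Corollary 3.16]{Laga}. We recall the argument, since we use it without any assumption on the degree.

\begin{lemma}\label{lem:divide}
If $X$ is an $A$-torsor with $\lambda_*[X]=c_\lambda$, then some $\ell\in\PicS_X(k)$ represents $\lambda$.
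\end{lemma}

\begin{proof}
By hypothesis there is a $k$-morphism $f\colon X\to\PicS^\lambda_A$ with $f(a+x)=\lambda(a)\otimes f(x)=t_a^*f(x)$. For $x\in X(k^{\sep})$, let $t_x\colon A_{k^{\sep}}\to X_{k^{\sep}}$ be the corresponding trivialization. Then $\ell=(t_x^{-1})^*f(x)$ represents $\lambda$. It does not depend on $x$, so it is Galois-invariant.
\end{proof}

\subsection{Theta groups}\label{subsec:theta}

We follow \cite[\S3]{Laga}. A \emph{symplectic module} over a scheme is a commutative finite \'etale group scheme $M$ of invertible order with a perfect alternating pairing $e\colon M\times M\to\G_m$. A \emph{theta group} for $M$ is a central extension $\cG$ of $M$ by $\G_m$ with commutator pairing $e$. An isomorphism of theta groups is \emph{framed} if it is the identity on $\G_m$ and on $M$. Theta groups exist and are framed isomorphic \'etale locally. Their framed automorphisms are the maps $\tilde x\mapsto e(m,x)\tilde x$ with $m\in M$, where $x$ is the image of $\tilde x$. An \emph{inversion} on $\cG$ is an automorphism that is the identity on $\G_m$ and $-1$ on $M$.

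\begin{theorem}[{Laga \cite[Corollaries 3.20, 3.32 and 4.11]{Laga}}]\label{thm:laga}
Let $\lambda$ be a polarization of invertible degree on $A/k$, and let $M$ be a symplectic module over $k$.
\begin{enumerate}
\item The answer to Question \ref{q2} is yes for $\lambda$ if and only if $A[\lambda]$, with its Weil pairing, admits a theta group.
\item The following are equivalent: $\lambda$ is symmetrically representable; $A[\lambda]$ admits a theta group with an inversion; $s_\lambda\in\lambda_*\HH^1(k,A[2])$.
\item $M$ admits a theta group if and only if its $2$-primary part does.
\end{enumerate}
\end{theorem}

Let $n$ be twice the exponent of $M$. The $n$-torsion $\cG[n]$ of a theta group is a central extension of $M$ by $\mu_n$, and $\cG$ is its pushout along $\mu_n\to\G_m$. If $M$ is defined over a field $k$, choose a theta group $\cG$ over $k^{\sep}$ and put $\cH=\cG[n](k^{\sep})$. Consider the pairs $(\sigma,g)\in\Gal_k\times\Aut(\cH)$ such that $g$ acts as $\sigma$ on $\mu_n$ and on $M$. They form an extension of $\Gal_k$ by $M$, whose class we denote by
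\[
\theta_M\in\HH^2(k,M).
\]
By Galois descent, $M$ admits a theta group over $k$ if and only if $\theta_M=0$. The class $\theta_M$ is compatible with field extensions. If $M$ is $2$-primary, its vanishing is therefore unaffected by extensions of odd degree and by purely inseparable extensions.

We say that $k$ has \emph{property $(\Theta)$} if every symplectic module over $k$ admits a theta group.

\begin{lemma}\label{lem:ascent}
If a symplectic module admits a theta group, then so does each of its orthogonal direct summands. If $k$ has property $(\Theta)$, then so does every algebraic extension of $k$.
\end{lemma}

\begin{proof}
For the first claim, restrict the central extension to the summand. For the second, a symplectic module over an algebraic extension is defined over a finite separable subextension $k'$. Let $M$ be such a module over $k'$. The induced module of $M$, with the induced pairing, is a symplectic module over $k$. Its base change to $k'$ has $M$ as an orthogonal direct summand, so the first claim applies.
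\end{proof}

\section{Proofs of Theorems \ref{thm:global} and \ref{thm:realize}}\label{sec:global}

\subsection{Polarizations over global fields}

Let $k$ be a global field, and let $\langle\ ,\ \rangle\colon\Sha(A)\times\Sha(A^\vee)\to\Q/\Z$ be the Cassels--Tate pairing. Let $S$ and $S'$ be the quotients of the $2$-primary parts of $\Sha(A)$ and $\Sha(A^\vee)$ by their maximal divisible subgroups. These groups are finite, and the induced pairing $S\times S'\to\Q/\Z$ is perfect \cite[Theorem I.6.13]{ADT}. Poonen and Stoll \cite[Corollary 2 and Theorem 5]{PS} prove that
\begin{equation}\label{eq:PS}
c_\lambda\in\Sha(A^\vee)[2]\qquad\text{and}\qquad\langle x,\lambda x\rangle=\langle x,c_\lambda\rangle\quad\text{for all }x\in\Sha(A).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Suppose that $x\in S$ is orthogonal to $\lambda S$. In particular $\langle x,\lambda x\rangle=0$, so $\langle x,c_\lambda\rangle=0$ by \eqref{eq:PS}. Since the pairing is perfect, the image of $c_\lambda$ in $S'$ lies in $\lambda S$. Some positive integer multiple of the identity of $A^\vee$ factors through $\lambda$, so $\lambda\Sha(A)$ contains every divisible subgroup of $\Sha(A^\vee)$. Hence $c_\lambda=\lambda_*[X]$ for some $[X]\in\Sha(A)$.

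By Lemma \ref{lem:divide}, some $\ell\in\PicS_X(k)$ represents $\lambda$. The obstruction to lifting $\ell$ to $\Pic(X)$ lies in the kernel of $\Br(k)\to\Br(X)$. As $X$ has points over all completions, every element of this kernel is locally trivial, and hence zero.
\end{proof}

\subsection{Realizing symplectic modules}

The idea is to lift the alternating pairing to a bilinear pairing on a permutation module, and to embed that module in the torsion of a Weil restriction.

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Let $(M,e)$ have exponent $m$, and put $n=2m$. Choose an elliptic curve $E/k$ and let $L_0=k(M,E[n])$, so that $\mu_n\subset L_0$. By compactness, there is a finite Galois extension $L/k$ containing $L_0$ with the following property: each involution in $G=\Gal(L/k)$ acts on $L_0$ either trivially or as some involution of $\Gal_k$ does. In the second case it inverts $\mu_n$, by the Artin--Schreier theorem.

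Let $\Sigma=G\times M$, with $G$ acting by translation on the first factor. Let $\pi\colon\Sigma\to M$ be the equivariant surjection $(g,x)\mapsto gx$. We claim that there is an equivariant map $b\colon\Sigma\times\Sigma\to\mu_n$ with
\begin{equation}\label{eq:b}
b(s,s')/b(s',s)=e(\pi s,\pi s').
\end{equation}
We define $b$ one $G$-orbit at a time; all orbits are free. On the diagonal, put $b=1$. Given two distinct orbits exchanged by transposition, put $b=e\circ(\pi\times\pi)$ on one and $b=1$ on the other. Each remaining orbit contains a pair $(s,gs)$ with $g$ an involution. Let $z=e(\pi s,g\pi s)\in\mu_m$. If $g$ is trivial on $L_0$, then $z=1$ and we put $b(s,gs)=1$. Otherwise we let $b(s,gs)$ be a square root $u\in\mu_n$ of $z$. Equivariance then gives $b(gs,s)=u^{-1}$, as required. This proves the claim.

Extend $\pi$ linearly and $b$ bilinearly to $P=(\Z/n\Z)[\Sigma]$, so that \eqref{eq:b} holds on $P$. Give $P\oplus\Hom(P,\mu_n)$ the pairing $((x,f),(x',f'))\mapsto f'(x)/f(x')$. This symplectic module is induced from $(\Z/n\Z\oplus\mu_n)^{\#M}\simeq E_L[n]^{\#M}$. It is therefore isomorphic to $B[n\lambda_0]$, where $B=\Res_{L/k}E_L^{\#M}$ and $\lambda_0$ is its natural principal polarization.

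By \eqref{eq:b}, the embedding $i\colon P\to B[n\lambda_0]$, $x\mapsto(x,b(\cdot,x))$, pulls the Weil pairing back to $e\circ(\pi\times\pi)$. Thus $R=i(\ker\pi)$ is isotropic. By \cite[\S23]{Mumford}, $n\lambda_0$ descends to a polarization $\lambda$ on $A=B/R$, and $A[\lambda]=R^\perp/R$ with the induced pairing. The submodule $i(P)/R$ is isomorphic to $(M,e)$. Since it is nondegenerate, it is an orthogonal direct summand.
\end{proof}

Combining this with Theorem \ref{thm:laga}(1), Lemma \ref{lem:ascent} and Theorem \ref{thm:global}, we obtain:

\begin{corollary}\label{cor:Theta}
A field $k$ has property $(\Theta)$ if and only if the answer to Question \ref{q2} is yes for all polarizations over $k$ of invertible degree. Every global field has property $(\Theta)$.
\end{corollary}

\section{Proofs of Theorems \ref{thm:fg} and \ref{thm:sym}}\label{sec:fourfolds}

\subsection{A family of fourfolds}

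Let $a,b,d\in k^\times$, with $a,b$ independent modulo squares and $d$ a nonsquare. Let $J$ be the Jacobian of the genus-$2$ curve
\[
y^2=(x^2-a)(x^2-b)(x^2-ab),
\]
and let $A_{a,b,d}=\Res_{k(\sqrt d)/k}J_{k(\sqrt d)}$. This is the twist of $J\times J$ by the exchange of the two factors, and we identify it with its dual by the product principal polarization. The matrix $\left(\begin{smallmatrix}3&1\\1&3\end{smallmatrix}\right)$ is symmetric, positive definite, and commutes with the exchange. It therefore defines a polarization $\lambda$ on $A_{a,b,d}$. Its elementary divisors are $1$ and $8$, so $\lambda$ has type $(1,1,8,8)$.

Write $\F_4=\F_2(\omega)$, and define the following elements of $\HH^1(k,\F_4)=\Hom(\Gal_k,\F_4)$:
\[
\chi=(a)+\omega(b),\qquad\bar\chi=(a)+\omega^2(b),\qquad h=(d).
\]
Thus $\chi$ is surjective and $\bar\chi(\sigma)=\chi(\sigma)^2$. Cup products are formed with the multiplication of $\F_4$.

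\begin{definition}
The triple $(a,b,d)$ is \emph{obstructed} over $k$ if the equation
\begin{equation}\label{eq:F4}
\bar\chi\cup h=\chi\cup z+u\,(h\cup h)
\end{equation}
has no solution with $z\in\HH^1(k,\F_4)$ and $u\in\F_4$.
\end{definition}

Let $V=J[2]$, and let $s\in\HH^1(k,V)$ be the class of the torsor of quadratic refinements of its Weil pairing.

\begin{lemma}\label{lem:V}
There is an exact sequence $0\to\F_4\to V\to\F_4\to0$ whose connecting maps are cup product with $\chi$. The submodule $\F_4$ equals $\HH^0(k,V)$, and $s$ is the image of $\bar\chi$. Moreover, $s$ vanishes over every extension of $k$ over which $\chi$ is not surjective.
\end{lemma}

\begin{proof}
The module $V$ consists of the even subsets of the six roots, modulo complements, and the Weil pairing is the parity of the intersection. An odd subset $S$ defines the quadratic refinement $T\mapsto\#T/2+\#(S\cap T)\bmod 2$. So $s$ is the class of the torsor of odd subsets modulo complements.

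Let $g_i$, for $i\in\Z/3\Z$, be the element of $\Gal(k(\sqrt a,\sqrt b)/k)$ with $\chi(g_i)=\omega^i$. It fixes one pair of roots $P_i=\{\pm r_i\}$ pointwise, and exchanges the two roots in each of the other pairs. The $P_i$ are the nonzero elements of a submodule $U$ of order $4$. The nonzero elements of $V/U$ are the classes $Q_j$ of $\{r_{j+1},r_{j+2}\}$. Directly from the definitions,
\[
(g_i-1)Q_j=P_{-i-j},\qquad(g_i-1)\{r_0,r_1,r_2\}=P_i.
\]
Identify $V/U$ with $\F_4$ by $Q_j\mapsto\omega^j$, and $U$ with $\F_4$ by $P_j\mapsto\omega^{-j}$. The first formula then says that $\sigma-1\colon V/U\to U$ is multiplication by $\chi(\sigma)$. This gives the connecting maps and $\HH^0(k,V)=U$. The second formula says that $s$ is represented by $\sigma\mapsto\chi(\sigma)^2$. Finally, $g_i$ fixes the odd subset $\{r_i\}$, which gives the last claim.
\end{proof}

\begin{proposition}\label{prop:obstructed}
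If $(a,b,d)$ is obstructed, then $(A_{a,b,d},\lambda)$ is not symmetrically representable.
\end{proposition}

\begin{proof}
Write $A=A_{a,b,d}$. The diagonal $i$ and the sum $p$ give an exact sequence
\[
0\to V\xrightarrow{\,i\,}A[2]\xrightarrow{\,p\,}V\to0,
\]
whose connecting maps are cup product with $h$. The maps $i$ and $p$ are dual to each other, and $\lambda=i\circ p$ on $A[2]$. So $e_2(x,\lambda y)$ is the pullback along $p$ of the Weil pairing of $V$. Pulling back quadratic refinements gives
\begin{equation}\label{eq:s}
s_\lambda=i_*s.
\end{equation}

Suppose that $\lambda$ is symmetrically representable. By Theorem \ref{thm:laga}(2), $i_*s=i_*p_*x$ for some $x\in\HH^1(k,A[2])$. Hence $s=p_*x+u\cup h$ for some $u\in\HH^0(k,V)=\F_4$. Since $p_*x\cup h=0$, we get $s\cup h=u\cup h\cup h$ in $\HH^2(k,V)$. By Lemma \ref{lem:V}, the class $\bar\chi\cup h+u(h\cup h)$ therefore lies in the kernel of $\HH^2(k,\F_4)\to\HH^2(k,V)$. This kernel is $\chi\cup\HH^1(k,\F_4)$, so \eqref{eq:F4} has a solution.
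\end{proof}

\subsection{A reciprocity law}

In this subsection $k$ is a global field.

\begin{lemma}\label{lem:reciprocity}
The triple $(a,b,d)$ is obstructed if the following conditions hold:
\begin{enumerate}
\item $[k_v(\sqrt a,\sqrt b):k_v]\le2$ for every place $v$;
\item $(d)\cup(-1)=0$;
\item the number of places $v$ such that $d$ is not a norm from $k_v(\sqrt a,\sqrt b)$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
By (2), $h\cup h=0$. Suppose that $\bar\chi\cup h=\chi\cup z$. By (1), at each place we can write $\chi_v=g_v\eta_v$, where $g_v\in\F_4^\times$ and $\eta_v\in\HH^1(k_v,\F_2)$ is the character, possibly trivial, that cuts out $k_v(\sqrt a,\sqrt b)$. Then $\bar\chi_v=g_v^2\eta_v=g_v\chi_v$. In $\HH^2(k_v,\F_4)$ we therefore have
\[
\bar\chi\cup z=g_v(\chi\cup z)=g_v(\bar\chi\cup h)=g_v^3(\eta_v\cup h)=\eta_v\cup h.
\]
Extend the local invariants $\inv_v\colon\HH^2(k_v,\F_2)\to\F_2$ linearly over $\F_4$. The invariants of the global class $\bar\chi\cup z$ sum to $0$. On the other hand, $\sum_v\inv_v(\eta_v\cup h)=1$ by (3). This is a contradiction.
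\end{proof}

For example, $(13,17,5)$ satisfies these conditions over $\Q$. Indeed, $17$ is a square in $\Q_2$ and $\Q_{13}$, and $13$ is a square in $\Q_{17}$, which gives (1). The equality $5=1^2+2^2$ gives (2). The places in (3) are $5$, $13$ and $17$.

\begin{lemma}\label{lem:exist}
Every global field contains a triple satisfying the conditions of Lemma \ref{lem:reciprocity}.
\end{lemma}

\begin{proof}
Let $S$ be a nonempty finite set of places containing the archimedean and dyadic ones. Let $H_S/k$ be the finite abelian extension corresponding to the subgroup $k^\times\prod_{v\in S}k_v^{\times2}\prod_{v\notin S}\mathcal{O}_v^\times$ of the id\`eles. If a divisor supported outside $S$ has trivial Artin symbol in $H_S$, then it agrees outside $S$ with the divisor of an element of $k^\times$ that is a square at all places of $S$.

Choose $a$ such that neither $a$ nor $-a$ is a square. Choose $S$ to contain the places that ramify in $k(\sqrt a)$, and choose $\mathfrak q\notin S$ split completely in $H_S(\sqrt a)$. There is an element $b$ that is a square at the places of $S$ and has divisor $\mathfrak q$ outside $S$. At each place of $S'=S\cup\{\mathfrak q\}$, one of $a$ and $b$ is a square, and $k(\sqrt a,\sqrt b)$ is unramified outside $S'$. This gives (1).

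Considering valuations at $\mathfrak q$ shows that $a,b$ remain independent modulo squares over $k(\sqrt{-1})$. So there are elements $g_1,g_2,g_3$ of
\[
\Gal\big(H_{S'}(\sqrt a,\sqrt b,\sqrt{-1})/k(\sqrt{-1})\big)
\]
with product $1$, each acting nontrivially on $k(\sqrt a,\sqrt b)$. By Chebotarev's theorem, they are the Frobenius elements of distinct places $\mathfrak p_1,\mathfrak p_2,\mathfrak p_3\notin S'$ of $k$. Let $d$ be a square at the places of $S'$, with divisor $\mathfrak p_1+\mathfrak p_2+\mathfrak p_3$ outside $S'$. Since $-1$ is a square at each $\mathfrak p_i$, the class $(d)\cup(-1)$ is everywhere locally trivial, which gives (2). The places in (3) are exactly the three $\mathfrak p_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Take $(A_{a,b,d},\lambda)$ for a triple given by Lemma \ref{lem:exist}. It is not symmetrically representable, by Lemma \ref{lem:reciprocity} and Proposition \ref{prop:obstructed}. By condition (1), Lemma \ref{lem:V} and \eqref{eq:s}, the class $s_\lambda$ vanishes over every completion.
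\end{proof}

\subsection{Ramified quadratic twists}

Let $\mathcal{O}$ be a discrete valuation ring with fraction field $k$, uniformizer $t$, and residue field $K$ of characteristic not $2$. We write $(A^t,\lambda^t)$ for the quadratic twist of $(A,\lambda)$ by $k(\sqrt t)$.

\begin{lemma}\label{lem:twist}
Let $(A,\lambda)$ be a polarized abelian variety over $k$ of $2$-power degree with good reduction. If the answer to Question \ref{q2} is yes for $(A^t,\lambda^t)$, then the reduction of $(A,\lambda)$ is symmetrically representable over $K$.
\end{lemma}

\begin{proof}
We may assume that $k$ is complete. Let $M=A^t[\lambda^t]$, and let $n$ and $\cH$ be as in Section \ref{subsec:theta}. By Theorem \ref{thm:laga}(1), $\Gal_k$ acts on $\cH$ compatibly with its actions on $\mu_n$ and $M$. Wild inertia is trivial on $\mu_n$ and $M$. It therefore acts on $\cH$ through the $2$-group of framed automorphisms, and hence trivially.

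The tame quotient of $\Gal_k$ is $I\rtimes\Gal_K$, where $I$ is procyclic and $\Gal_K$ is the stabilizer of a compatible system of roots of $t$. A generator of $I$ acts on $\cH$ by an automorphism $\iota$ that is trivial on $\mu_n$ and is $-1$ on $M$. For $x\in\cH$ we have $\iota(x)=cx^{-1}$ with $c\in\mu_n$, so $\iota^2(x)=c\,\iota(x)^{-1}=x$. Thus the image of $I$ is $\{1,\iota\}$. The group $\Gal_K$ normalizes this image, so it commutes with $\iota$.

Since $\Gal_K$ fixes $\sqrt t$, the $\Gal_K$-module $M$ is the kernel of the reduction of $\lambda$. So $\cH$ and $\iota$ define a theta group with an inversion for this kernel over $K$. Now apply Theorem \ref{thm:laga}(2).
\end{proof}

\begin{proposition}\label{prop:lift}
Let $a,b,d\in\mathcal{O}^\times$ reduce to an obstructed triple over $K$. Then $(a,b,d)$ is obstructed over $k$, and the answer to Question \ref{q2} is no for $(A_{a,b,d}^t,\lambda^t)$.
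\end{proposition}

\begin{proof}
There is a specialization homomorphism of rings $\HH^*(k,\F_2)\to\HH^*(K,\F_2)$ sending $(u)$ to the class of the reduction of $u$ for each unit $u$. It is obtained by completing and restricting to the subgroup $\Gal_K$ of the tame quotient. It would carry a solution of \eqref{eq:F4} over $k$ to one over $K$, which proves the first claim. The pair $(A_{a,b,d},\lambda)$ has good reduction, equal to the fourfold attached to the reduced triple. The second claim therefore follows from Lemma \ref{lem:twist} and Proposition \ref{prop:obstructed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fg}]
The field $k$ is the function field of a curve over an infinite finitely generated subfield. So $k$ has a discrete valuation whose residue field is infinite, finitely generated, of the same characteristic and of smaller transcendence degree. By induction, starting from Lemmas \ref{lem:reciprocity} and \ref{lem:exist} and using the first claim of Proposition \ref{prop:lift}, every infinite finitely generated field contains an obstructed triple. The second claim then gives a counterexample over $k$ of type $(1,1,8,8)$.

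Taking the product with $g-4$ principally polarized elliptic curves does not change the kernel of the polarization. By Theorem \ref{thm:laga}(1), the product is again a counterexample.
\end{proof}

The example in the introduction is the case $\mathcal{O}=\Q[t]_{(t)}$ and $(a,b,d)=(13,17,5)$.

\section{Proof of Theorem \ref{thm:curves}}\label{sec:curves}

For a scheme $U$ over a perfect field $K$, we write $\bar U$ for its base change to $\bar K$.

\subsection{Procyclic Sylow subgroups}

\begin{proposition}\label{prop:procyclic}
Suppose that the Sylow $2$-subgroups of $\Gal_K$ are trivial or isomorphic to $\Z_2$. Then every finitely generated extension $k/K$ of transcendence degree $1$ has property $(\Theta)$.
\end{proposition}

\begin{proof}
Let $M$ be a symplectic module over $k$. By Theorem \ref{thm:laga}(3), we may assume that it is $2$-primary. Extend the constants to the perfect closure of $K$, replace $K$ by its algebraic closure in $k$, and extend the constants again to the fixed field of a Sylow $2$-subgroup. None of these steps affects the vanishing of $\theta_M$. We may thus assume that $k=K(C)$ for a smooth, projective, geometrically connected curve $C$, and that $\Gal_K$ is trivial or $\Z_2$. Let $\sigma$ be a topological generator of $\Gal_K$.

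Extend $M$ to a symplectic module over a dense affine open $j\colon U\hookrightarrow C$, and let $n$ be twice its exponent. Put $H=\HH^1(\bar U,M)$ and $H_c=\HH^1_c(\bar U,M)$. Poincar\'e duality \cite[\S V.2]{EC} gives a perfect $\Gal_K$-invariant pairing of finite groups
\[
\langle\ ,\ \rangle\colon H\times H_c\to\HH^2_c(\bar U,\mu_n)=\Z/n\Z.
\]
Theta groups for $M$ form a gerbe banded by $M$, and $\HH^2(\bar U,M)=0$. So the framed isomorphism classes of theta groups over $\bar U$ form a torsor $\mathcal{T}$ under $H$, with a compatible action of $\Gal_K$.

For $\cG\in\mathcal{T}$, extension by the trivial group gives a central extension of sheaves of groups on $\bar C$:
\[
1\to j_!\mu_n\to j_!\cG[n]\to j_!M\to1.
\]
Let $q_{\cG}\colon H_c\to\Z/n\Z$ be its connecting map, which sends a $j_!M$-torsor to the class of its gerbe of lifts. By functoriality,
\begin{equation}\label{eq:natural}
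q_{\sigma\cG}(\sigma x)=q_{\cG}(x).
\end{equation}
Twisting $\cG$ by $a\in H$ replaces $\cG[n]$ by its Baer sum with the commutative extension defined by $a\in\HH^1(\bar U,\Hom(M,\mu_n))$. Connecting maps are additive under Baer sums, and the connecting map of the commutative extension is cup product with $a$ up to sign. Hence
\begin{equation}\label{eq:baer}
q_{\cG+a}(x)=q_{\cG}(x)\pm\langle a,x\rangle.
\end{equation}

Fix $\cG$ and write $\sigma\cG=\cG+a$. By \eqref{eq:natural} and \eqref{eq:baer}, $a$ is orthogonal to every $\sigma$-invariant element of $H_c$. By duality, $a=(\sigma-1)a'$ for some $a'\in H$. The class $\cG-a'\in\mathcal{T}$ is then Galois-invariant. The obstruction to descending it to $U$ lies in $\HH^2(K,\HH^0(\bar U,M))$, which is zero. So $M$ admits a theta group over $U$, and hence over $k$.
\end{proof}

\subsection{A symplectic module over $K(y)$}

In this subsection and the next, $K$ is a perfect field containing a primitive $16$th root of unity $\zeta$ and two elements that are independent modulo squares. Kummer theory gives a surjective homomorphism $(\alpha,\beta)\colon\Gal_K\to(\Z/16\Z)^2$. Put
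\[
B_\sigma=\begin{pmatrix}\alpha(\sigma)&\beta(\sigma)\\\beta(\sigma)&0\end{pmatrix}.
\]
Let $T=(\Z/16\Z)^2\oplus(\Z/16\Z)^2$, with the alternating form $\Omega((u,v),(u',v'))=u\cdot v'-u'\cdot v$. A symmetric matrix $B$ defines an element $\nu(B)\colon(u,v)\mapsto(u+Bv,v)$ of $\Sp(T)$. Let $W=T/8T$, with the pairing $e=\zeta^{2\Omega}$ and with $\sigma\in\Gal_K$ acting by $\nu(B_\sigma)$. The vector $e_1=((1,0),(0,0))$ of $W$ is Galois-invariant.

Let $U_0=\mathbb{P}^1_K\setminus\{0,1,\infty\}$, with coordinate $y$. Let $h,\epsilon\colon\pi_1(U_0)\to\{0,1\}$ be the quadratic characters of $y$ and $y-1$. Define
\[
\psi=5^h(-1)^\epsilon\colon\pi_1(U_0)\to(\Z/8\Z)^\times,\qquad N=(\Z/8\Z)(\psi),\qquad M=W\otimes N.
\]
Since $\psi^2=1$, the sheaf $N$ is self-dual and $M$ is a symplectic module over $K(y)$. Let $w\in\HH^1(U_0,N)$ be the class of the cocycle $4h$.

This cocycle is inflated from $(\Z/8\Z)^\times$, where it takes the values $0,4,4,0$ on $1,3,5,7$. As $4=(3-1)\cdot2=(5-1)\cdot1$, it is a coboundary on each cyclic subgroup. In other words:
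\begin{equation}\label{eq:wang}
\text{$w$ vanishes on every subgroup on which $\psi$ is not surjective.}
\end{equation}

\begin{lemma}\label{lem:theta}
We have $\theta_M=w\cup\alpha e_1$, where $\alpha e_1\in\HH^1(K,W)$.
\end{lemma}

\begin{proof}
Give $\mu_{16}\times T$ the product $(c,x)(c',x')=(cc'\zeta^{\Omega(x,x')},x+x')$. The elements $(1,8x)$ form a central subgroup. The quotient $\cH$ is a central extension of $T/8T$ by $\mu_{16}$, of exponent $16$ and with commutator pairing $e$. We may therefore use it to compute $\theta_M$.

The group $\Sp(T)$ acts on $\cH$ through the second coordinate. An element of the form $1+8X$ multiplies $(c,x)$ by $(-1)^{\Omega(x,Xx)}$. In particular, the scalar $9$ acts trivially. The element $\nu(8B_\sigma)$ multiplies $(c,(u,v))$ by $(-1)^{v\cdot B_\sigma v}=(-1)^{\alpha(\sigma)v_1}$, so it is the framed automorphism given by $4\alpha(\sigma)e_1$.

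The map $D\colon(u,v)\mapsto(5u,13v)$ lies in $\Sp(T)$ and reduces to the scalar $5$ on $T/8T$. It satisfies $D^2=9$ and $D\nu(B)D^{-1}=\nu(9B)$. For $\sigma\in\Gal_{K(y)}$, the element
\[
g_\sigma=(-1)^{\epsilon(\sigma)}\nu(B_\sigma)D^{h(\sigma)}
\]
lifts the action of $\sigma$ on $M$. In $\Aut(\cH)$ we have $g_\sigma g_\tau=\nu(8h(\sigma)B_\tau)\,g_{\sigma\tau}$. Hence $\theta_M$ is the class of the cocycle $(\sigma,\tau)\mapsto4h(\sigma)\alpha(\tau)e_1$.
\end{proof}

\subsection{Nonvanishing of the obstruction}

We need two properties of $W$ and one of $w$.

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item The class $4\alpha e_1\in\HH^1(K,W)$ is nonzero.
\item Let $P$ be a closed point of $U_0$, and let $f\colon N_P\to W$ be a homomorphism of $\Gal_{K(P)}$-modules. Then $f_*(w|_P)=0$ in $\HH^1(K(P),W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $4\alpha e_1$ is the coboundary of $(u,v)$, then $\alpha v_1+\beta v_2=4\alpha$ and $\beta v_1=0$ modulo $8$. Since $(\alpha,\beta)$ is surjective, the first equation gives $v_1=4$ and the second gives $v_1=0$.

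(2) Let $m=f(1)$. If $4m=0$, then $f$ kills the cocycle $4h$. Otherwise $m$ has order $8$. Since $(\sigma-1)^2=0$ on $W$, we then have $(\psi(\sigma)-1)^2\equiv0\bmod8$ for all $\sigma\in\Gal_{K(P)}$. So $\psi$ takes values in $\{1,5\}$ on this group, and $w|_P=0$ by \eqref{eq:wang}.
\end{proof}

Identify $\mu_8$ with $\Z/8\Z$ using $\zeta^2$. For a dense open $U\subset U_0$, write $\langle\ ,\ \rangle$ for the Poincar\'e pairing $\HH^1(\bar U,N)\times\HH^1_c(\bar U,N)\to\Z/8\Z$.

\begin{lemma}\label{lem:z}
The class $w$ lifts to a class $z\in\HH^1_c(U_0,N)$. The image $\bar z\in\HH^1_c(\bar U_0,N)$ of $z$ satisfies $\langle w,\bar z\rangle=4$.
\end{lemma}

\begin{proof}
At the points $0$, $1$ and $\infty$, the functions $y-1$, $y$ and $y(y-1)$ respectively are squares in the henselization of $K(y)$. By \eqref{eq:wang}, $w$ vanishes over these three fields. Hence it lifts to $\HH^1_c(U_0,N)$.

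The image $H_!$ of $\HH^1_c(\bar U_0,N)\to\HH^1(\bar U_0,N)$ consists of the classes that vanish on the inertia groups at $0,1,\infty$. Poincar\'e duality induces a perfect pairing $H_!\times H_!\to\Z/8\Z$. We compute $H_!$. Cocycles with values in $N$ factor through the maximal pro-$2$ quotient of $\pi_1(\bar U_0)$. This quotient is generated by inertia elements $\gamma_0,\gamma_1$ at $0$ and $1$, with $\psi(\gamma_0)=5$ and $\psi(\gamma_1)=-1$. A class in $H_!$ is represented by a cocycle $\xi$ with $\xi(\gamma_1)=0$ and $\xi(\gamma_0)\in(5-1)N$, so $\xi$ is $0$ or $4h$. The cocycle $4h$ is not a coboundary, since no $c\in\Z/8\Z$ satisfies both $2c=0$ and $4c=4$.

Thus $H_!=\{0,w\}$ has order $2$. Since the pairing is perfect, $\langle w,\bar z\rangle=4$.
\end{proof}

\begin{proposition}\label{prop:nontheta}
The symplectic module $M$ admits no theta group over $K(y)$.
\end{proposition}

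\begin{proof}
Suppose that $\theta_M=0$. By Lemma \ref{lem:theta}, $w\cup\alpha e_1$ vanishes in $\HH^2(U,M)$ for some $U=U_0\setminus Z$, where $Z$ is a finite set of closed points. Put $H_c=\HH^1_c(\bar U,N)$. Since $\HH^2(\bar U,M)=0$, the Hochschild--Serre spectral sequence gives a map
\[
\HH^2(U,M)\to\HH^1(K,\HH^1(\bar U,M)),\qquad\text{where}\quad\HH^1(\bar U,M)=W\otimes\HH^1(\bar U,N)=\Hom(H_c,W).
\]
It sends $w\cup\alpha e_1$ to the class of $\sigma\mapsto\alpha(\sigma)e_1\otimes w$; signs play no role because $2w=0$. This class vanishes. So there is a group homomorphism $f\colon H_c\to W$ with
\begin{equation}\label{eq:f}
\sigma f(x)-f(\sigma x)=\langle w,x\rangle\,\alpha(\sigma)e_1\qquad\text{for all }\sigma\in\Gal_K,\ x\in H_c.
\end{equation}

Let $N_Z=\HH^0(\bar Z,N)$. There is an exact sequence of $\Gal_K$-modules
\[
0\to N_Z\to H_c\to\HH^1_c(\bar U_0,N)\to0.
\]
As $w$ is defined on $U_0$, the value $\langle w,x\rangle$ depends only on the image of $x$ in $\HH^1_c(\bar U_0,N)$. By \eqref{eq:f}, the restriction of $f$ to $N_Z$ is therefore Galois-equivariant.

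Choose a lift $x\in H_c$ of the invariant class $\bar z$, and let $\xi(\sigma)=\sigma x-x\in N_Z$. By \eqref{eq:f} and Lemma \ref{lem:z},
\[
4\alpha(\sigma)e_1=\sigma f(x)-f(x)-f(\xi(\sigma)).
\]
Hence $4\alpha e_1=-f_*[\xi]$ in $\HH^1(K,W)$.

It remains to identify $[\xi]$. The class $z$ is an $N$-torsor on $U_0$, of class $w$, together with trivializations near $0$, $1$ and $\infty$. To lift $\bar z$ to $H_c$ is to choose in addition a point in the fiber of this torsor over each point of $\bar Z$. So under Shapiro's isomorphism
\[
\HH^1(K,N_Z)=\bigoplus_{P\in Z}\HH^1(K(P),N_P),
\]
the class $[\xi]$ corresponds to $(w|_P)_P$. Let $f_P$ be the restriction of $f$ to the summand of $N_Z$ given by a geometric point over $P$. Then
\[
f_*[\xi]=\sum_{P\in Z}\operatorname{cores}_{K(P)/K}f_{P*}(w|_P),
\]
which is zero by Lemma \ref{lem:W}(2). Thus $4\alpha e_1=0$, contradicting Lemma \ref{lem:W}(1).
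\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Conditions (1) and (2) are equivalent by Corollary \ref{cor:Theta}. Since $-1$ is a sum of squares in $K$, the group $\Gal_K$ is torsion-free. So (3) implies (2) by Proposition \ref{prop:procyclic}.

Suppose that (3) fails. There is a finite extension $K_1$ of the perfect closure of $K$, containing $\mu_{16}$, such that a compositum $kK_1$ is the function field of a smooth, projective, geometrically connected curve $C/K_1$ with a rational point. Let $K'$ be the fixed field of a Sylow $2$-subgroup of $\Gal_{K_1}$. Then $\Gal_{K'}$ is open in a Sylow $2$-subgroup of $\Gal_K$.

A torsion-free pro-$2$ group with a procyclic open subgroup has cohomological dimension at most $1$, by \cite{Serre}. It is therefore free, and it is procyclic by Schreier's index formula. Hence $\Gal_{K'}$ is not procyclic, and $K'$ contains two elements that are independent modulo squares.

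By Riemann--Roch, there is a function $y\in K'(C)$ whose only pole lies at the rational point and has odd order. Then $[K'(C):K'(y)]$ is odd. Proposition \ref{prop:nontheta} gives a $2$-primary symplectic module $M$ over $K'(y)$ with $\theta_M\neq0$, and this class remains nonzero over $K'(C)$. Since $K'(C)$ is algebraic over $k$, Lemma \ref{lem:ascent} shows that (2) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:functionfields}]
In each case the field $k$ is finitely generated of transcendence degree $1$ over a subfield $K$ that is either a nonarchimedean local field or a rational function field $F(x)$. Then $K(\sqrt{-1})$ has a biquadratic extension, so the Sylow $2$-subgroups of its absolute Galois group are not procyclic. By Theorem \ref{thm:curves}, $k(\sqrt{-1})$ does not have property $(\Theta)$. By Lemma \ref{lem:ascent}, neither does $k$, and we conclude by Corollary \ref{cor:Theta}.
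\end{proof}

\end{document}
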